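# Limits of stagewise learning: The exact risk profile of regression with subquadratic memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boosting on fresh batches, stochastic gradient descent and other stagewise procedures discard their data as they proceed. We determine the smallest prediction risk that such procedures can attain in noisy linear regression with Gaussian features. Computation is unrestricted. We require only that batches have size $o(n)$ and that $o(n^2)$ bits pass from one batch to the next. For every bounded prior and every dimension $p$, no such procedure beats the Gaussian sequence model at the signal-to-noise ratio $t$ that solves $\sigma^2t+2I(t)=n$, where $I$ is the information function of that model. A boosting procedure with $O(p\log(np))$ bits attains this risk. Consequently, tuned stochastic gradient descent is asymptotically minimax among learners with subquadratic memory, and the message passing threshold for sparse signals is an unconditional barrier for them. For isotropic signals we also solve the problem with any fixed number of large batches: the best residual adjustment is ridge regression, and no procedure with two or more such batches matches bagging.

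## 1 Introduction

When the number of features $p$ is proportional to the sample size $n$, the risk of a prediction procedure can be a non-monotone function of $\gamma=p/n$. Patil, Kuchibhotla, Wei and Rinaldo (2022) removed this behavior with two general constructions. The first is a form of bagging. The second is a form of boosting, in which a predictor trained on one batch is corrected using its residuals on a fresh batch.

Bagging is now well understood. For isotropic linear models, optimally subsampled bagging of the ridgeless estimator matches optimally tuned ridge regression (Patil, Du and Kuchibhotla, 2023). Section 5 of the 2022 paper also asks which residual adjustment is best, whether boosting can match bagging, and what can be gained from $k$ steps. Since the adjustment may be arbitrary, answering these questions requires a lower bound over all procedures.

Stagewise procedures have one feature in common: they keep a summary of each batch and forget the batch itself. Known memory lower bounds for regression give the required sample size only up to a constant factor. Under proportional asymptotics, that constant is the whole risk profile. This leads to the following question:

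> *What is the best risk profile of a learner that cannot remember its data?*

We answer it exactly for the model $y_i=\langle x_i,\theta\rangle+\sigma w_i$ with Gaussian features and noise. Given a prior on $\theta$, let $I(t)$ and $\mathrm{mmse}(t)$ be the mutual information and the Bayes risk for the observation $\sqrt t\,\theta+\mathcal N(0,\mathrm{Id})$.

**Theorem 1.1 (Informal).** *Suppose that the information in this observation concentrates, as it does for i.i.d., spherical and sparse priors, and that $p\log p=o(n^2)$. Among one-pass learners with $o(n^2)$ bits of memory, the smallest excess risk is $\mathrm{mmse}(t)+o(1)$, away from jumps of this function, where*
$$\sigma^2t+2I(t)=n. \tag{1}$$

For example, let $\theta$ be an unknown unit vector. The sample sizes needed for excess risk $\rho$ are
$$\frac np=\sigma^2\Big(\frac1\rho-1\Big)+\log\frac1\rho\quad\text{(subquadratic memory)},\qquad \frac np=\sigma^2\Big(\frac1\rho-1\Big)+1-\rho\quad\text{(ridge or bagging)}. \tag{2}$$
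Forgetting therefore costs $p\{\log(1/\rho)-1+\rho\}$ observations, at every noise level.

**Core idea: reduction to the sequence model.** Before each batch, we reveal a center $c$ around which the posterior of $\theta$ is strongly sub-Gaussian. A rate-distortion argument shows that all these centers together carry $o(n)$ nats. Relative to $c$, a batch of size $b$ splits into two parts. The correlation of the features with the residuals is nearly a sequence-model observation with signal-to-noise ratio $b/(\sigma^2+\|\theta-c\|^2)$. The remainder depends on $\theta$ only through a rank-one change of covariance. It holds order $b$ nats, but a short message cannot retain them. Summing over batches gives $dn=(\sigma^2+\mathrm{mmse}(t))\,dt$, which integrates to (1).

### 1.1 Summary of results

- **Lower bound.** Theorem 2.2 bounds the risk of every stagewise learner from below. It is non-asymptotic and dimension-free, and it holds with high probability for every prior on the unit ball.
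- **Matching procedure.** Theorem 3.1 attains the bound by boosting with a denoiser. Corollaries 3.2–3.4 give the limiting profile, the optimality of stochastic gradient descent, and the exact threshold for sparse signals.
- **Large batches.** Theorem 4.1 identifies the best $k$-step procedure for isotropic signals and shows that it is strictly worse than bagging. This answers the questions above in that model.

### 1.2 Other related work

**Memory lower bounds.** Raz (2016) proved that learning parities quickly needs quadratic memory; see also Garg, Raz and Tal (2018). Steinhardt and Duchi (2015) obtained rates for sparse regression with memory below $p$. For nearly noiseless regression to accuracy $\epsilon$ with subquadratic memory, Sharan, Sidford and Valiant (2019) proved that $\Omega(p\log\log(1/\epsilon))$ observations are needed. OpenAI (2026a,b) obtained $\Omega(p\log(1/\epsilon))$ in the noiseless model. These last results concern the spherical prior and are order bounds. They cover vanishing noise and vanishing error, which ours do not. To our knowledge, no exact risk profile was known under a memory constraint of this kind.

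**Online Bayesian learning.** Learning curves for optimized online rules go back to Kinouchi and Caticha (1992) and Opper (1996). For product priors, curves of the type derived here describe the algorithms of Rossi, Kabashima and Inoue (2016) and Manoel et al. (2017). These works study particular update rules or families of rules. Our main contribution is the converse over all learners.

**Techniques.** Posterior replicas are used to bound the information in a message by OpenAI (2026b). Lemma 2.4 applies this idea after the first-order part of the batch has been removed, which makes the constant exact. Lemma 2.3 comes from the optimality conditions of rate-distortion theory (Berger, 1971). It is in the spirit of the low-entropy decompositions of Eldan (2020) and El Alaoui and Montanari (2022). Lemma S.3 combines the identity of Duncan (1970) with Barron's (1985) likelihood ratio inequality for code lengths.

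### 1.3 Organization and notation

Section 2 states the lower bound. Sections 3 and 4 treat small and large batches, and Section 5 discusses what remains open. Proofs are in the Supplement.

We write $\mathbb B$ for the closed unit ball of $\mathbb R^p$, $\mathcal L(\cdot)$ for a law, $H$ for entropy, and $\mathrm{KL}$ for relative entropy. Logarithms are natural. The letter $C$ denotes a positive constant that depends only on $\sigma$ and may change from line to line.

## 2 General lower bound for stagewise learners

### 2.1 Setting

Fix $\sigma>0$. We observe
$$y_i=\langle x_i,\theta\rangle+\sigma w_i,\qquad x_i\sim\mathcal N(0,\mathrm{Id}_p),\quad w_i\sim\mathcal N(0,1),\qquad 1\le i\le n,$$
with all $x_i$ and $w_i$ independent. The excess prediction risk of $\hat\theta$ is $\|\hat\theta-\theta\|^2$. A known nonsingular feature covariance $\Sigma$ reduces to this case by whitening, with $\theta=\Sigma^{1/2}\beta$.

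**Definition 2.1 (Stagewise learner).** A *$(b,m)$-learner* divides the observations in advance into consecutive batches of size at most $b$. After each batch but the last, it computes a state $W_j\in\{0,1\}^m$ from $W_{j-1}$ and that batch. It computes $\hat\theta$ from its final state and the last batch. The maps are arbitrary measurable functions, and may depend on $j$, the prior, $\sigma$, and an independent random seed.

The case $b=1$ is the usual one-pass streaming model. When $p\asymp n$, a budget $m=o(n^2)$ allows a learner to keep $o(p/\log p)$ vectors in $\mathbb R^p$ at polynomial precision.

### 2.2 The sequence-model profile

Let $\pi$ be a prior on $\mathbb B$. The sequence model observes $Y_t=t\theta+G_t$, where $G$ is a standard Brownian motion in $\mathbb R^p$. Let $\mu_t(Y_t)$ be the posterior mean under $\pi$. For $\theta\in\mathbb B$, define
$$R_\theta(t)=\mathbb E_\theta\|\theta-\mu_t(Y_t)\|^2\in[0,4],\qquad I_\theta(t)=\frac12\int_0^tR_\theta(u)\,du,\qquad N_\theta(t)=\sigma^2t+2I_\theta(t).$$
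Averaging $R_\theta$ and $I_\theta$ over $\theta\sim\pi$ gives $\mathrm{mmse}(t)$ and $I(t)$. The function $N_\theta$ has slope in $[\sigma^2,\sigma^2+4]$. Let $t_\theta$ be its inverse.

The profile at sample size $n$ is $R_\theta(t_\theta(n))$. Because it can drop abruptly, we average it over a window. For $n_1<n_2$, set
$$\bar R_\theta(n_1,n_2)=\frac{1}{t_\theta(n_2)-t_\theta(n_1)}\int_{t_\theta(n_1)}^{t_\theta(n_2)}R_\theta(u)\,du .$$

### 2.3 Main result

**Theorem 2.2 (Risk lower bound).** *Let $p\ge1$, let $\pi$ be any prior on $\mathbb B$, and let $\hat\theta$ be the output of any $(b,m)$-learner. Put*
$$\varepsilon=\max\Big\{\Big(\frac bn\Big)^{1/2},\ \Big(\frac{m+n}{n^2}\Big)^{1/5}\Big\}.$$
*Then, for $\theta\sim\pi$ and every $\eta\in(0,1)$,*
$$\mathbb P\Big(\|\hat\theta-\theta\|^2<\bar R_\theta\big(n,(1+\eta)n\big)-\eta\Big)\le \frac{C\varepsilon}{\eta^4}.$$

The proof rests on two lemmas. The first produces the centers.

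**Lemma 2.3 (Sub-Gaussian decomposition).** *For every law $\nu$ on $\mathbb B$ and every $\lambda>0$, there is a joint law of $(\theta,c)$ on $\mathbb B\times\mathbb B$ with $\theta\sim\nu$ such that*
$$\mathbb E\big[e^{\langle u,\theta-c\rangle}\mid c\big]\le e^{\|u\|^2/(4\lambda)}\ \text{ for all }u,\qquad I(\theta;c)\le\lambda\big(\mathbb E\|\theta-\mathbb E\theta\|^2-\mathbb E\|\theta-c\|^2\big).$$
*It can be chosen measurably in $\nu$.*

The second controls the remainder of a batch. For $\alpha\in\mathbb R^p$, let $P_\alpha$ be the law of a matrix with $d$ independent rows distributed as $\mathcal N(0,(\mathrm{Id}+\alpha\alpha^\top)^{-1})$.

**Lemma 2.4 (Short messages lose covariance information).** *Let $\alpha$ be a bounded random vector, let $\tilde X\sim P_\alpha$ given $\alpha$, and let $\varphi$ take at most $2^m$ values. Given $\tilde X$, draw $\alpha_1,\dots,\alpha_q$ independently from $\mathcal L(\alpha\mid\tilde X)$. Let $\Pi_l$ be the projection onto the span of $\alpha_1,\dots,\alpha_{l-1}$. Then*
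$$\mathbb E\,\mathrm{KL}\big(P_\alpha\circ\varphi^{-1}\,\|\,P_0\circ\varphi^{-1}\big)\le\frac mq+\frac d{2q}\Big(\mathbb E\|\alpha\|^2+\sum_{l=1}^q\mathbb E\|\Pi_l\alpha_l\|^2\Big).$$

## 3 Application 1: Streaming procedures

### 3.1 Formal description

For an integer $h\ge1$, define the smoothed denoiser
$$g_t(y)=\mathbb E\Big[\frac1h\int_{t-h}^t\mu_u(Y_u)\,du\ \Big|\ Y_t=y\Big],$$
where $\mu_u$ is the prior mean for $u\le0$. The expectation is over a Brownian bridge, so it does not depend on $\theta$.

**Algorithm 1 (Denoised residual boosting).**

*Inputs:* a prior $\pi$ and integers $k,h$. Set $b=\lfloor n/k\rfloor$.

*Procedure:*

1. Initialize $Y=0$ and $T=0$.
2. For $j=1,\dots,k$:
   - Set $c_j=g_T(Y)$.
   - On the next $b$ observations $(X,y)$, form the residuals $r=y-Xc_j$. Let $\hat s_j^2$ be $\|r\|^2/b$ clipped to $[\sigma^2,\sigma^2+4]$, and let $\tau_j=\lceil b/\hat s_j^2\rceil$.
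   - Update $Y\leftarrow Y+\tau_jc_j+\sqrt{\tau_j}\,X^\top r/\|r\|$ and $T\leftarrow T+\tau_j$.
3. Return the $c_j$ with the smallest $\hat s_j^2$.

Step 3 is hold-out selection, as in the framework of Patil et al. (2022). Both $X^\top r$ and $\|r\|^2$ are running sums, so the algorithm can read one observation at a time.

### 3.2 Risk behavior

**Theorem 3.1 (Matching upper bound).** *For every $\eta\in(0,1)$ there is $n_0(\eta,\sigma)$ with the following property. For all $n\ge n_0$, all $p$ and all $\pi$, Algorithm 1 with suitable $k,h$ can be run as a $(1,Cp\log(np))$-learner such that, for every $\theta\in\mathbb B$,*
$$\mathbb P_\theta\Big(\|\hat\theta-\theta\|^2>\bar R_\theta\big((1-\eta)n,n\big)+\eta\Big)\le\eta .$$

Thus any budget between $Cp\log(np)$ and $o(n^2)$ bits gives the same profile. We call a sequence of learners *subquadratic* if $b=o(n)$ and $m=o(n^2)$.

**Corollary 3.2 (Limiting risk profile).** *Let $n\to\infty$, with $p$ and $\pi$ depending on $n$. Suppose that $I_\theta(nt)/n\to\mathcal I(t)$ in $\pi$-probability for each $t\ge0$, with $\mathcal I$ deterministic. Then $\mathcal I$ is concave. Let $t_*$ solve $\sigma^2t+2\mathcal I(t)=1$. Every subquadratic sequence satisfies*
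$$\liminf\mathbb E\|\hat\theta-\theta\|^2\ge2\mathcal I'(t_*+),$$
*and Algorithm 1 achieves $\limsup\mathbb E\|\hat\theta-\theta\|^2\le2\mathcal I'(t_*-)$.*

For instance, let $p/n\to\gamma$, and let the coordinates of $\sqrt p\,\theta$ be i.i.d. copies of a variable $\Theta\in[-1,1]$. The hypothesis holds by the law of large numbers. In terms of the scalar function $\mathrm{mmse}_\Theta$, the optimal risk is $\mathrm{mmse}_\Theta(t)$, where
$$\frac1\gamma=\sigma^2t+\int_0^t\mathrm{mmse}_\Theta(u)\,du .$$
This profile is monotone in $\gamma$. Without a memory constraint, the corresponding fixed-point equation has $t\,\mathrm{mmse}_\Theta(t)$ in place of the integral (Reeves and Pfister, 2019).

### 3.3 Dense and sparse signals

**Corollary 3.3 (Optimality of stochastic gradient descent).** *Let $p/n\to\gamma\in(0,\infty)$, and let $\rho\in(0,1)$ solve $1/\gamma=\sigma^2(1/\rho-1)+\log(1/\rho)$. Every subquadratic sequence satisfies*
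$$\liminf\ \sup_{\theta\in\mathbb B}\mathbb E_\theta\|\hat\theta-\theta\|^2\ge\rho .$$
*Stochastic gradient descent with deterministic step sizes and $O(p\log p)$ bits attains this value.*

**Corollary 3.4 (Exact threshold for sparse signals).** *Let $\theta$ consist of $K$ independent blocks of length $B$. Each block has a single nonzero entry $K^{-1/2}$ at a uniform position. Suppose that $B\to\infty$ and $n/(K\log B)\to a\in(0,\infty)$.*

1. *If $a<2(1+\sigma^2)$, every subquadratic sequence has $\liminf\mathbb E\|\hat\theta-\theta\|^2\ge1$, the risk of the zero predictor.*
2. *If $a>2(1+\sigma^2)$, the risk of Algorithm 1 tends to zero.*

**Remark 3.5 (Comparison with the computational threshold).** With unrestricted memory and computation, recovery is possible above the smaller value $a=2/\log(1+\sigma^{-2})$ when $B$ is a suitable power of $K$ (Joseph and Barron, 2012). The value $2(1+\sigma^2)$ is the large-$B$ threshold of approximate message passing (Barbier and Krzakala, 2017). Corollary 3.4 shows that a one-pass learner needs quadratic memory to cross it, however much it computes.

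## 4 Application 2: $k$-step procedures with large batches

The one-step procedure of Patil et al. (2022) uses two batches whose sizes are proportional to $p$. We now allow such batches, for isotropic signals.

**Theorem 4.1 (Best $k$-step procedure).** *Let $\theta\sim\mathcal N(0,\mathrm{Id}/p)$. Fix $k$, and consider learners with $k$ batches of sizes $b_j$, where $b_j/p\to\delta_j\in(0,\infty)$, and with $m=o(p^2)$. Set $\rho_0=1$, and define $\rho_j\in(0,\rho_{j-1})$ by*
$$\frac1{\rho_j}=\frac1{\rho_{j-1}}+\frac{\delta_j}{\sigma^2+\rho_j}. \tag{3}$$
*Then $\liminf\mathbb E\|\hat\theta-\theta\|^2\ge\rho_k$. The bound is attained by ridge regression on the residuals: starting from $c_0=0$, update on batch $j$ by*
$$c_j=c_{j-1}+\big(X^\top X+\sigma^2p\,\rho_{j-1}^{-1}\mathrm{Id}\big)^{-1}X^\top(y-Xc_{j-1}).$$

**Remark 4.2 (Boosting does not match bagging).** Let $\delta=\sum_j\delta_j$. The risk of optimal ridge regression on all the data, and hence of optimal ridgeless bagging, solves $(1/\rho-1)(\sigma^2+\rho)=\delta$. The left side is strictly decreasing in $\rho$. For $k\ge2$, summing (3) gives $(1/\rho_k-1)(\sigma^2+\rho_k)<\delta$. So $\rho_k$ is strictly larger than the bagged risk, whatever base procedure and adjustments are used.

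The table evaluates the limiting formulas at $\gamma=1$, $\sigma^2=1/4$ and unit signal energy. Its first two rows use the formulas of Patil et al. (2022).

| Procedure | Excess risk |
|---|---|
| Zero-step ridgeless, one subsample | 0.75 |
| One-step ridgeless, one subsample | 0.62 |
| Best subquadratic learner | 0.48 |
| Best learner with two equal batches | 0.44 |
| Optimal ridge or bagging | 0.39 |

## 5 Discussion

With subquadratic memory, the only usable part of a small batch is the correlation between its features and the current residuals. This determines the optimal risk profile for every bounded signal structure. Three questions remain open.

**Several passes.** Our proof uses the independence of each batch from the past. Can a bounded number of passes with $o(n^2)$ bits beat the fixed point of approximate message passing? We expect not, but we have not proved it.

**Large batches with general priors.** Theorem 4.1 relies on the Gaussian prior. For other priors, computation within a large batch can cross a phase transition, so the answer should involve the full Bayes risk of that batch.

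**Other models.** We assume Gaussian features and a fixed $\sigma>0$, and our error terms are additive. Some noise is necessary for general priors, since one exact observation identifies any member of a finite set. Extensions to other feature distributions and to classification would be of interest.

---

# Supplement

## S.1 Helper lemmas

We repeatedly use the Donsker–Varadhan inequality $\mathbb E_{\nu'}F\le\mathrm{KL}(\nu'\|\nu)+\log\mathbb E_\nu e^F$.

**Lemma S.1 (Four inequalities).**

*(a) For laws $P,Q$ and an event $E$, we have $P(E)\log(1/Q(E))\le\mathrm{KL}(P\|Q)+\log2$.*

*(b) Suppose $\mathbb E_\nu e^{\langle u,\Delta\rangle}\le e^{\|u\|^2/(4\lambda)}$ for all $u$. For every orthogonal projection $\Pi$ of rank at most $q$ and every law $\nu'$,*
$$\mathbb E_{\nu'}\|\Pi\Delta\|^2\le\big(2\,\mathrm{KL}(\nu'\|\nu)+q\big)/\lambda .$$

*(c) Let $\Gamma$ be the Gram matrix of $\alpha_1,\dots,\alpha_q$, and let $\Pi_l$ project onto the span of $\alpha_1,\dots,\alpha_{l-1}$. Then*
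$$\log\det(\mathrm{Id}+\Gamma)\ge\sum_l\big\{\log(1+\|\alpha_l\|^2)-\|\Pi_l\alpha_l\|^2\big\}.$$

*(d) Suppose $W$ is discrete and each pair $(\alpha_l,W)$ has the law of $(\alpha,W)$. For every law $\nu$,*
$$q\,\mathbb E\,\mathrm{KL}\big(\mathcal L(\alpha\mid W)\,\|\,\nu\big)\le H(W)+\mathrm{KL}\big(\mathcal L(\alpha_1,\dots,\alpha_q)\,\|\,\nu^{\otimes q}\big).$$

*Proof.* (a) Take $F=\mathbf 1_E\log(1/Q(E))$.

(b) For an independent standard Gaussian vector $z$,
$$\mathbb E_\nu e^{\lambda\|\Pi\Delta\|^2/2}=\mathbb E_z\mathbb E_\nu e^{\sqrt\lambda\langle\Pi z,\Delta\rangle}\le\mathbb E_ze^{\|\Pi z\|^2/4}\le2^{q/2}.$$
Now take $F=\lambda\|\Pi\Delta\|^2/2$.

(c) The matrix $\mathrm{Id}+\Gamma$ is the Gram matrix of the vectors $(\alpha_l,\mathbf e_l)$, with $\mathbf e_l$ the standard basis of $\mathbb R^q$. The squared distance of the $l$th vector from the span of its predecessors is at least $1+\|\alpha_l\|^2-\|\Pi_l\alpha_l\|^2$. The determinant is the product of these squared distances, and $\log$ is 1-Lipschitz on $[1,\infty)$.

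(d) Relative entropy with respect to a product measure is superadditive. So the left side is at most
$$\mathbb E\,\mathrm{KL}(\mathcal L(\alpha_{1:q}\mid W)\|\nu^{\otimes q})=I(\alpha_{1:q};W)+\mathrm{KL}(\mathcal L(\alpha_{1:q})\|\nu^{\otimes q}),$$
and the mutual information is at most $H(W)$. ∎

**Lemma S.2 (Decomposition of a batch).** *Fix $\theta,c\in\mathbb B$, and put $\Delta=\theta-c$ and $s^2=\sigma^2+\|\Delta\|^2$. For a batch $(X,y)$ of size $b$, let $r=y-Xc$. Multiply $X$ on the left by an orthogonal matrix, measurable in $r$, whose first row is $r^\top/\|r\|$. Call the first row of the result $\xi^\top$, and call the other rows $\tilde X$.*

*The batch is a function of $(c,r,\xi,\tilde X)$. We have $r\sim\mathcal N(0,s^2\mathrm{Id}_b)$, and $\tilde X\sim P_{\Delta/\sigma}$ with $d=b-1$, independently of $(r,\xi)$. For any function $\tau=\tau(r)\ge0$,*
$$\mathbb E\,\mathrm{KL}\big(\mathcal L(\xi\mid r)\,\|\,\mathcal N(\sqrt\tau\Delta,\mathrm{Id})\big)\le C\big\{1+\mathbb E(\sqrt\tau-\sqrt b/s)^2\big\}.$$

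*Proof.* Given $r$, the rows of $X$ are independent Gaussians with means $r_i\Delta/s^2$ and covariance
$$\mathrm{Id}-\Delta\Delta^\top/s^2=(\mathrm{Id}+\Delta\Delta^\top/\sigma^2)^{-1}.$$
The rotation preserves independence and covariance. It gives the first row mean $\|r\|\Delta/s^2$ and the other rows mean zero. The relative entropy is therefore at most
$$\tfrac12\|\Delta\|^2\big(\|r\|/s^2-\sqrt\tau\big)^2+\tfrac12\log(s^2/\sigma^2).$$
Finally, $\|\Delta\|\le2$ and $\mathbb E(\|r\|/s-\sqrt b)^2\le2$. ∎

**Lemma S.3 (Cumulative error in the sequence model).** *Let $0\le t'\le t$, and write $\mu_u=\mu_u(Y_u)$.*

*(a) For every $\theta\in\mathbb B$ and $a\ge0$,*
$$\mathbb E_\theta\exp\Big\{a\int_{t'}^t\big(\|\theta-\mu_u\|^2-R_\theta(u)\big)du\Big\}\le e^{72a^2t}.$$

*(b) Let $\theta\sim\pi$. Let $f_u\in\mathbb B$ be predictable for the filtration generated by $Y$ and an independent seed. For $x>0$,*
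$$\mathbb P\Big(\int_{t'}^t\big(\|\theta-f_u\|^2-R_\theta(u)\big)du<-8x\Big)\le e^{-x}+3e^{-x^2/(8t)}.$$

*Proof.* The information density is
$$\iota_t=-\log\int\exp\big\{\langle\vartheta-\theta,G_t\rangle-t\|\vartheta-\theta\|^2/2\big\}\,\pi(d\vartheta).$$
Itô's formula gives
$$\iota_t=\frac12\int_0^t\|\theta-\mu_u\|^2du+\int_0^t\langle\theta-\mu_u,dG_u\rangle,$$
so $\mathbb E_\theta\iota_t=I_\theta(t)$. Since $\iota_t$ is 2-Lipschitz in $G_t$, the variable $\iota_t-I_\theta(t)$ is sub-Gaussian with variance proxy $4t$, given $\theta$. The same holds for any stochastic integral over $[t',t]$ whose integrand has norm at most 2.

The integral in (a) is twice a signed sum of three such variables. Hölder's inequality proves (a).

For (b), the innovation process $Y_t-\int_0^t\mu_u\,du$ is a Brownian motion in the given filtration. Hence $\mathbb E\Lambda=1$, where
$$\log\Lambda=\int_{t'}^t\langle f_u-\mu_u,\,dY_u-\mu_u\,du\rangle-\frac12\int_{t'}^t\|f_u-\mu_u\|^2du .$$
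Substituting $dY_u=\theta\,du+dG_u$ gives
$$\frac12\int_{t'}^t\|\theta-f_u\|^2du=\iota_t-\iota_{t'}+\int_{t'}^t\langle f_u-\theta,dG_u\rangle-\log\Lambda .$$
Apply the sub-Gaussian tail bound to the first three terms on the right, and Markov's inequality to $\Lambda$. ∎

## S.2 Proofs related to the lower bound

### Proof of Lemma 2.3

For a law $\kappa$ on $\mathbb B$, put $Z_\kappa(\theta)=\int e^{-\lambda\|\theta-c\|^2}\kappa(dc)$. The functional $\int\log Z_\kappa\,d\nu$ is jointly weakly continuous in $(\nu,\kappa)$ on a compact metric space. It therefore has a maximizer $\kappa$ that is measurable in $\nu$.

Perturbing $\kappa$ toward a point mass shows that
$$F(c):=\int\frac{e^{-\lambda\|\theta-c\|^2}}{Z_\kappa(\theta)}\,\nu(d\theta)\le1\qquad\text{for }c\in\mathbb B.$$
This extends to all $c\in\mathbb R^p$, because projecting $c$ onto $\mathbb B$ decreases its distance to every $\theta\in\mathbb B$. Since $\int F\,d\kappa=1$, we have $F=1$ almost everywhere under $\kappa$.

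Let $(\theta,c)$ have density $e^{-\lambda\|\theta-c\|^2}/Z_\kappa(\theta)$ with respect to $\nu\otimes\kappa$. Its marginals are $\nu$ and $\kappa$. For every $v$,
$$\mathbb E\big[e^{2\lambda\langle v,\theta-c\rangle-\lambda\|v\|^2}\mid c\big]=F(c+v)\le1 .$$
Taking $v=u/(2\lambda)$ proves the first claim.

For the second, $I(\theta;c)=-\lambda\mathbb E\|\theta-c\|^2-\mathbb E\log Z_\kappa(\theta)$. Comparing $\kappa$ with the point mass at $\mathbb E\theta$ gives $-\mathbb E\log Z_\kappa(\theta)\le\lambda\mathbb E\|\theta-\mathbb E\theta\|^2$. ∎

### Proof of Lemma 2.4

Let $\nu=\mathcal L(\alpha)$ and $W=\varphi(\tilde X)$. Define
$$L_\alpha=\frac{dP_\alpha}{dP_0}=(1+\|\alpha\|^2)^{d/2}e^{-\|\tilde X\alpha\|^2/2},\qquad \bar L=\int L_\alpha\,\nu(d\alpha).$$
By convexity,
$$A:=\mathbb E\log\bar L=\mathrm{KL}(\mathcal L(\tilde X)\|P_0)\le\mathbb E\,\mathrm{KL}(P_\alpha\|P_0)\le\tfrac d2\,\mathbb E\|\alpha\|^2 .$$
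Let $D$ be the quantity to be bounded. By the chain rule and data processing,
$$D=I(\alpha;W)+\mathrm{KL}(\mathcal L(W)\|P_0\circ\varphi^{-1})\le I(\alpha;W)+A .$$

The pair $(\alpha_{1:q},\tilde X)$ has density $\bar L^{1-q}\prod_lL_{\alpha_l}$ with respect to $\nu^{\otimes q}\otimes P_0$. Let $f$ be the density of $\alpha_{1:q}$ with respect to $\nu^{\otimes q}$, and let $Z(\alpha_{1:q})=\int\prod_lL_{\alpha_l}\,dP_0$. Then
$$\mathbb E\big[f\,\bar L^{q-1}/Z\big]=\int f\,d\nu^{\otimes q}=1 .$$
Jensen's inequality gives $\mathbb E\log f\le\mathbb E\log Z-(q-1)A$. Lemma S.1(d) gives $qI(\alpha;W)\le m+\mathbb E\log f$. Together these yield
$$qD\le m+A+\mathbb E\log Z .$$

It remains to bound $Z$. With $\Gamma$ the Gram matrix of the replicas, a Gaussian integral and Lemma S.1(c) give
$$\log Z=\frac d2\Big\{\sum_l\log(1+\|\alpha_l\|^2)-\log\det(\mathrm{Id}+\Gamma)\Big\}\le\frac d2\sum_l\|\Pi_l\alpha_l\|^2 .\qquad∎$$

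### Proof of Theorem 2.2

We may fix the seed and project $\hat\theta$ onto $\mathbb B$. We may also assume that $\varepsilon/\eta^4$ is below a small constant depending on $\sigma$, since otherwise the claim is trivial. Note that $\varepsilon\ge n^{-1/5}$.

Set $q=\lceil\varepsilon^2n\rceil$ and $\lambda=\varepsilon n$. Merge consecutive batches so that there are $k\le2\varepsilon^{-2}$ of them, with sizes $b_j\le2q$. The result is still a stagewise learner with $m$ bits. Write $W_k=\hat\theta$.

**Step 1: An augmented transcript.** Start from an empty transcript $\mathcal T_0$. At stage $j$, apply Lemma 2.3 to $\mathcal L(\theta\mid\mathcal T_{j-1})$, and draw $c_j$ given $\theta$ using fresh randomness. Define
$$\Delta_j=\theta-c_j,\quad s_j^2=\sigma^2+\|\Delta_j\|^2,\quad \ell_j=\lceil n\|\Delta_j\|^2\rceil,\quad \bar s_j^2=\sigma^2+\ell_j/n,\quad \tau_j=b_j/\bar s_j^2 .$$
Decompose batch $j$ around $c_j$ into $(r_j,\xi_j,\tilde X_j)$, as in Lemma S.2. Set
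$$\mathcal T_j=(\mathcal T_{j-1},c_j,\ell_j,r_j,\xi_j,W_j).$$
Let $P$ be the law of $(\theta,\mathcal T_k)$.

**Step 2: A reference law.** Define $Q$ by drawing $\theta\sim\pi$ and then, at each stage, drawing in order:

1. $c_j$ from its $P$-conditional law given $\mathcal T_{j-1}$ alone;
2. $\ell_j$ uniformly from $\{0,\dots,4n\}$, which determines $\bar s_j$ and $\tau_j$;
3. $r_j\sim\mathcal N(0,\bar s_j^2\mathrm{Id})$;
4. $\xi_j\sim\mathcal N(\sqrt{\tau_j}(\theta-c_j),\mathrm{Id})$;
5. $W_j$ by running the learner on the batch built from $(c_j,r_j,\xi_j)$ and an independent $\tilde X_j\sim P_0$.

Only the fourth draw involves $\theta$. With $T_j=\tau_1+\dots+\tau_j$, it can be realized as
$$\xi_j=(Y_{T_j}-Y_{T_{j-1}}-\tau_jc_j)/\sqrt{\tau_j}.$$
So under $Q$, the transcript is produced adaptively from the sequence model and an independent seed.

**Step 3: The two laws are close.** We claim that
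$$\mathrm{KL}(P\|Q)\le C\varepsilon n. \tag{E.1}$$
By the chain rule, it suffices to add the contributions of the five draws.

*Centers.* Let $v_j=\mathbb E\|\theta-\mathbb E[\theta\mid\mathcal T_j]\|^2$ under $P$. Since $c_j$ is part of $\mathcal T_j$, Lemma 2.3 gives
$$I(\theta;c_j\mid\mathcal T_{j-1})\le\lambda(v_{j-1}-v_j).$$
These terms sum to at most $\lambda v_0\le\varepsilon n$.

*Labels, residuals and first rows.* Each $\ell_j$ contributes $\log(4n+1)$. Since $0\le\bar s_j^2-s_j^2\le1/n$, each $r_j$ contributes at most $\frac{b_j}2\log(\bar s_j^2/s_j^2)\le C$. Each $\xi_j$ contributes at most $C$, by Lemma S.2. The total per stage is at most $C\log(2n)\le C\varepsilon^3n$.

*States, for $j<k$.* Condition on $(\mathcal T_{j-1},c_j,\ell_j,r_j,\xi_j)$. Then $W_j$ is a function of $\tilde X_j$, and Lemma 2.4 applies with $\alpha=\Delta_j/\sigma$. The replicas of $\Delta_j$ are drawn from
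$$\nu'=\mathcal L(\Delta_j\mid\mathcal T_{j-1},c_j,\ell_j,\text{batch }j).$$
The law $\nu=\mathcal L(\Delta_j\mid\mathcal T_{j-1},c_j)$ is sub-Gaussian by Lemma 2.3. Moreover,
$$\mathbb E\,\mathrm{KL}(\nu'\|\nu)=I(\theta;\ell_j,\text{batch }j\mid\mathcal T_{j-1},c_j)\le\log(4n+1)+\frac{2b_j}{\sigma^2}\le Cq .$$
Here we used that one observation has relative entropy $\|\Delta_j\|^2/(2\sigma^2)$ from an observation with parameter $c_j$.

Apply Lemma S.1(b) conditionally on the data and the earlier replicas. It gives $\mathbb E\|\Pi_l\alpha_l\|^2\le Cq/\lambda$. The contribution of $W_j$ is therefore at most
$$m/q+C+Cq^2/\lambda\le C\varepsilon^3n .$$

*The output.* By data processing, $W_k$ contributes at most $\mathbb E\,\mathrm{KL}(P_{\Delta_k/\sigma}\|P_0)\le Cq$.

Since $k\le2\varepsilon^{-2}$, these bounds prove (E.1).

**Step 4: Conclusion.** Define $f_u=c_j$ for $u\in(T_{j-1},T_j]$, and $f_u=\hat\theta$ for $u>T_k$. Let $z=\eta^2n\sigma^2/(\sigma^2+4)^2$. Let $E$ be the event that
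$$\int_{t'}^t\big(\|\theta-f_u\|^2-R_\theta(u)\big)du<-z\quad\text{for some }0\le t'\le t\le2n/\sigma^2 .$$
This event depends only on $(\theta,\mathcal T_k)$.

Under $Q$, the process $f$ is predictable. Rounding $t'$ and $t$ to integers changes the integral by at most 8. Lemma S.3(b) and a union bound therefore give
$$Q(E)\le Cn^2e^{-\eta^4n/C}.$$
Our assumption on $\varepsilon/\eta^4$ makes $\eta^4n$ a large multiple of $n^{4/5}$, so the factor $Cn^2$ can be absorbed. Lemma S.1(a) and (E.1) now yield $P(E)\le C\varepsilon/\eta^4$.

Under $P$ we have $s_j\le\bar s_j$, and so
$$\sigma^2T_k+\int_0^{T_k}\|\theta-f_u\|^2du=\sum_j\tau_js_j^2\le n .$$
Outside $E$, it follows that $N_\theta(T_k)\le n+z$. Put $t_1=t_\theta(n)$ and $t_2=t_\theta((1+\eta)n)\le 2n/\sigma^2$. Then $T_k\le t_1+z/\sigma^2$, and hence
$$(t_2-t_1)\|\theta-\hat\theta\|^2+\frac{4z}{\sigma^2}\ge\int_{t_1}^{t_2}\|\theta-f_u\|^2du\ge(t_2-t_1)\,\bar R_\theta(n,(1+\eta)n)-z .$$
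Since $t_2-t_1\ge\eta n/(\sigma^2+4)$, the choice of $z$ gives $\|\theta-\hat\theta\|^2\ge\bar R_\theta(n,(1+\eta)n)-\eta$. ∎

## S.3 Proofs related to streaming procedures

### Proof of Theorem 3.1

Let $\delta$ be a small multiple of $\eta^2$, and take $k=\lceil\delta^{-2}\rceil$ and $h=\lceil\delta n\rceil$. Fix $\theta$. All limits below are as $n\to\infty$, uniformly in $p$, $\pi$ and $\theta$.

Extend $R_\theta(u)=R_\theta(0)$ to $u<0$, and put $S(t)=h^{-1}\int_{t-h}^tR_\theta$. This function is $(4/h)$-Lipschitz. With $T_j=\tau_1+\dots+\tau_j$, we have $\tau_j\le C\delta^2n$ and $T_k\le Cn$.

**Step 1: Finite precision.** The learner stores $Y$, $T$, the running sums, and the values $(Y,T,\hat s_j^2)$ of the best stage so far. Round each real number to a multiple of $(np)^{-6}$, and truncate it at magnitude $(np)^6$. This uses $Cp\log(np)$ bits.

Let $Y^{(j)}=\sum_{i\le j}(\tau_ic_i+\sqrt{\tau_i}\,\xi_i)$ be the exact sum formed from the $c_i$ and $\tau_i$ actually used. With probability tending to one, every batch satisfies $\|r\|\ge2$ and no running sum exceeds $(np)^2$. The stored vector is then within $1/n$ of $Y^{(j)}$ at every stage.

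The Jacobian of $\mu_u$ is a posterior covariance, of norm at most 1. So $g_t$ is 1-Lipschitz, and $\|c_{j+1}-g_{T_j}(Y^{(j)})\|\le1/n$.

**Step 2: Errors of the centers.** Jensen's inequality and Lemma S.3(a) give
$$\mathbb E_\theta\exp\big\{ah\big(\|\theta-g_t(Y_t)\|^2-S(t)\big)\big\}\le e^{72a^2t}.$$
Hence, in the sequence model,
$$\|\theta-g_t(Y_t)\|^2\le S(t)+\delta\quad\text{for all integers }0\le t\le Cn,$$
except with probability $e^{-\delta^4n/C}$.

Let $P$ be the law of the actual run. Let $Q$ be the law obtained by drawing each $\xi_j$ from $\mathcal N(\sqrt{\tau_j}(\theta-c_j),\mathrm{Id})$, given the past and the residuals, and leaving all other conditional laws unchanged. Under $Q$, the vectors $Y^{(j)}$ can be realized as $Y_{T_j}$.

Put $s_j^2=\sigma^2+\|\theta-c_j\|^2$. Under $P$ we have $\mathbb E(\hat s_j^2-s_j^2)^2\le C/b$, so Lemma S.2 gives $\mathrm{KL}(P\|Q)\le Ck$. By Lemma S.1(a), Step 1 and Chebyshev's inequality, with $P$-probability tending to one,
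$$\|\theta-c_j\|^2\le S(T_{j-1})+2\delta,\qquad|\hat s_j^2-s_j^2|\le\delta\qquad\text{for all }j\le k. \tag{E.2}$$

**Step 3: Progress.** On the event (E.2),
$$n-k\le\sum_j\tau_j\hat s_j^2\le\sum_j\tau_j\big\{\sigma^2+S(T_{j-1})+3\delta\big\}\le N_\theta(T_k)+C\delta n .$$
The last step uses the Lipschitz bound on $S$ and $\int_0^{T}S\le\int_0^TR_\theta+4h$.

Put $t_0=t_\theta((1-\eta)n)$ and $t_1=t_\theta(n)$. The display shows that $T_k\ge t':=t_1-C\delta n$. Since $t_1-t_0\ge\eta n/(\sigma^2+4)$, the average of $S$ over $[t_0,t']$ is at most
$$\bar R_\theta((1-\eta)n,n)+C\delta/\eta .$$
Every point of this interval is within $C\delta^2n$ of some $T_{j-1}$ with $j\le k$. So $\min_jS(T_{j-1})$ obeys the same bound, with a larger $C$. By (E.2), the selected center has squared error at most $\min_jS(T_{j-1})+4\delta$. Taking $\delta/\eta^2$ small enough completes the proof. ∎

### Proof of Corollary 3.2

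The function $\mathcal I$ is a limit of the concave functions $I(nt)/n$, by bounded convergence. The functions $I_\theta(nt)/n$ are 2-Lipschitz, so their convergence is locally uniform in probability.

Let $t(a)$ solve $\sigma^2t+2\mathcal I(t)=a$. It follows that $t_\theta(an)/n\to t(a)$. Hence $\bar R_\theta(a_1n,a_2n)$ converges in probability to twice the secant slope of $\mathcal I$ over $[t(a_1),t(a_2)]$. Apply Theorems 2.2 and 3.1, noting that squared errors within $\mathbb B$ are at most 4. Then let $\eta\to0$, slowly in $n$ for the upper bound. ∎

### Proof of Corollary 3.3

Take $\pi$ uniform on the unit sphere. By symmetry, $I_\theta=I$ on the sphere.

A $\mathcal N(0,\mathrm{Id}/p)$ vector can be written as $A\theta$, with an independent radius $A$. The chain rule gives
$$\frac p2\log(1+t/p)=I(A;\sqrt t\,A\theta+z)+\mathbb E\,I(A^2t),$$
where $z$ is standard Gaussian. The first term on the right is at most $t\,\mathbb E(A-1)^2/2\le t/p$. The second is within $t/\sqrt p$ of $I(t)$, because $I$ is $\frac12$-Lipschitz. Thus $\mathcal I(t)=\frac\gamma2\log(1+t/\gamma)$, and Corollary 3.2 gives the lower bound.

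For the upper bound, start from $c_0=0$ and update $c_{i+1}=c_i+a_ix_{i+1}(y_{i+1}-\langle x_{i+1},c_i\rangle)$. Then
$$\mathbb E\|c_{i+1}-\theta\|^2=\{1-2a_i+(p+2)a_i^2\}\,\mathbb E\|c_i-\theta\|^2+a_i^2p\sigma^2 .$$
Set $u_0=1$, $a_i=u_i/\{(p+2)u_i+p\sigma^2\}$ and $u_{i+1}=u_i(1-a_i)$. By induction, $\mathbb E\|c_i-\theta\|^2\le u_i$ for every $\theta\in\mathbb B$.

This recursion is an Euler scheme, with step $1/p$, for $u'=-u^2/(\sigma^2+u)$. Hence $u_n\to\rho$. Projecting each iterate onto $\mathbb B$ and rounding it to $O(\log p)$ bits per coordinate increases the risk by $o(1)$. ∎

### Proof of Corollary 3.4

By symmetry and independence, $I_\theta(t)=KJ(t/K)$ on the support of the prior. Here $J$ is the information function of a uniformly chosen basis vector of $\mathbb R^B$. It is concave, and $J(u)\le\min\{u/2,\log B\}$.

At $u=2x\log B$ with $x>1$, the largest coordinate identifies the basis vector with probability tending to one. Fano's inequality gives $J(u)\sim\log B$. By concavity, $J(2x\log B)/\log B\to\min\{x,1\}$ for every $x\ge0$.

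Therefore $\mathcal I(t)=\min\{t/2,1/a\}$. The solution $t_*$ lies below the corner $2/a$ when $a<2(1+\sigma^2)$, and above it when $a>2(1+\sigma^2)$. Apply Corollary 3.2. ∎

## S.4 Proof of Theorem 4.1

We use two standard consequences of the Marchenko–Pastur law (Verdú and Shamai, 1999). Let $X$ be a $b\times p$ standard Gaussian matrix with $b/p\to\delta$. Let $\rho\in(0,1]$, and let $\rho'>0$ solve $1/\rho'=1/\rho+\delta/(\sigma^2+\rho')$. Put
$$V=\big(p\rho^{-1}\mathrm{Id}+X^\top X/\sigma^2\big)^{-1}\preceq\mathrm{Id}/p .$$
Then $\operatorname{tr}V\to\rho'$ in $L^1$, and
$$\frac1p\,\mathbb E\log\det\Big(\mathrm{Id}+\frac{\rho X^\top X}{p\sigma^2}\Big)\to\delta\log\Big(1+\frac{\rho'}{\sigma^2}\Big)+\log\frac\rho{\rho'}-1+\frac{\rho'}\rho. \tag{E.3}$$

**Attainment.** With $\rho=\rho_{j-1}$, the ridge update satisfies
$$\mathbb E\|\theta-c_j\|^2=\frac{\mathbb E\operatorname{tr}(pV/\rho)^2}{p}\,\mathbb E\|\theta-c_{j-1}\|^2+\frac{\mathbb E\operatorname{tr}(VX^\top XV)}{\sigma^2}.$$
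The slope is at most 1, and the right side equals $\mathbb E\operatorname{tr}V$ when the incoming risk is $\rho$. By induction, the risk tends to $\rho_j$. Storing $O(\log p)$ bits per coordinate changes it by $o(1)$.

**Lower bound.** Fix the seed. We construct discrete centers $c_j$, with $c_0=0$. Writing $\mathcal G_j=(W_1,c_1,\dots,W_j,c_j)$, we show by induction that
$$D_j:=\mathbb E\,\mathrm{KL}\big(\mathcal L(\theta\mid\mathcal G_j)\,\|\,\mathcal N(c_j,\rho_j\mathrm{Id}/p)\big)=o(p)\qquad\text{for }0\le j<k .$$
Clearly $D_0=0$. Suppose that $D_{j-1}=o(p)$. Write $\rho=\rho_{j-1}$, $\rho'=\rho_j$, $\delta=\delta_j$ and $\mathcal G=\mathcal G_{j-1}$, and let $(X,y)$ be batch $j$.

*Step 1: The posterior after the batch.* Let $\hat c=c_{j-1}+VX^\top(y-Xc_{j-1})/\sigma^2$. Then $\mathcal N(\hat c,V)$ is the posterior for the prior $\mathcal N(c_{j-1},\rho\,\mathrm{Id}/p)$. With $\nu=\mathcal L(\theta\mid\mathcal G,X,y)$, the chain rule gives
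$$\mathbb E\,\mathrm{KL}(\nu\|\mathcal N(\hat c,V))\le D_{j-1}=o(p).$$

For $e\sim\mathcal N(0,V)$ and $0\le a\le p/4$, we have
$$\mathbb E\exp\{a\,|\|e\|^2-\operatorname{tr}V|\}\le2\exp(2a^2/p),\qquad \mathbb E\exp\langle u,e\rangle\le\exp\{\|u\|^2/(2p)\}.$$
The Donsker–Varadhan inequality therefore yields
$$\mathbb E\big|\|\theta-\hat c\|^2-\rho'\big|\to0,\qquad\mathbb E\big\|\mathbb E[\theta\mid\mathcal G,X,y]-\hat c\big\|^2\to0. \tag{E.4}$$
If $j=k$, the output is a function of $(\mathcal G,X,y)$. Its risk is then at least $\rho_k-o(1)$ by (E.4), which proves the theorem. So assume $j<k$.

*Step 2: Rounding.* Let $c_j$ be the point of $p^{-2}\mathbb Z^p$ nearest to $\hat c$. Since $\mathbb E\|\hat c\|^2=O(1)$, we have $H(c_j)=O(p\log p)$. Also $\|c_j-\hat c\|\le p^{-3/2}$ and $\mathbb E\|V^{-1}\|_{\mathrm{op}}^2=O(p^2)$. Hence (E.4) holds with $c_j$ in place of $\hat c$, and
$$\mathbb E\,\mathrm{KL}(\nu\|\mathcal N(c_j,V))=o(p). \tag{E.5}$$

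*Step 3: Replicas.* Let $q=\lceil(m+p\log p)^{1/2}\rceil$. Then $q=o(p)$ and $H(W_j,c_j)=o(qp)$. Draw $\theta_1,\dots,\theta_q$ independently from $\nu$, and put $e_l=\theta_l-c_j$.

Let $\phi=\mathcal N(0,\rho'\mathrm{Id}/p)$. Lemma S.1(d), applied conditionally on $\mathcal G$, gives
$$qD_j\le o(qp)+\mathbb E\,\mathrm{KL}\big(\mathcal L(e_{1:q}\mid\mathcal G)\,\|\,\phi^{\otimes q}\big). \tag{E.6}$$

To bound the last term, we introduce two laws for $(e_{1:q},X)$. Under $Q_1$, the matrix $X$ is standard Gaussian, and the $e_l$ are independent $\mathcal N(0,V)$ vectors given $X$. Under $Q_2$, the $e_l$ are independent with law $\phi$. Given them, $X$ has density
$$\det(\mathrm{Id}+\Gamma/\sigma^2)^{b_j/2}\exp\Big\{-\sum_l\|Xe_l\|^2/(2\sigma^2)\Big\}$$
relative to the standard Gaussian law, where $\Gamma$ is the Gram matrix of the $e_l$.

By (E.5) and convexity, $\mathbb E\,\mathrm{KL}(\mathcal L(e_{1:q},X\mid\mathcal G)\|Q_1)=o(qp)$. By data processing, the last term of (E.6) is then at most $o(qp)+\mathbb E\log(dQ_1/dQ_2)$. The terms $\|Xe_l\|^2$ cancel in this ratio, leaving
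$$2\log\frac{dQ_1}{dQ_2}=q\log\det\Big(\mathrm{Id}+\frac{\rho X^\top X}{p\sigma^2}\Big)+qp\log\frac{\rho'}\rho+p\Big(\frac1{\rho'}-\frac1\rho\Big)\sum_l\|e_l\|^2-b_j\log\det\Big(\mathrm{Id}+\frac\Gamma{\sigma^2}\Big). \tag{E.7}$$

Let $\Pi_l$ project onto the span of $e_1,\dots,e_{l-1}$. Lemma S.1(b) with $\lambda=p/2$, together with (E.5), gives $\max_l\mathbb E\|\Pi_le_l\|^2\to0$. Lemma S.1(c) and (E.4) then give
$$\mathbb E\log\det(\mathrm{Id}+\Gamma/\sigma^2)\ge q\{\log(1+\rho'/\sigma^2)-o(1)\}.$$
Insert this bound, (E.3) and (E.4) into the expectation of (E.7). All terms of order $qp$ cancel, so $\mathbb E\log(dQ_1/dQ_2)\le o(qp)$. By (E.6), $D_j=o(p)$, which completes the induction. ∎
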